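\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\fin}{f_{\mathrm{in}}}
\newcommand{\mm}{\mathsf m}
\newcommand{\M}{\mathcal M}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[The Landau equation with hard potentials]{Existence, uniqueness and non-uniqueness\\ for the Landau equation with hard potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We treat the inhomogeneous Landau equation with $\gamma\in[0,1]$ on the whole space. A local solution exists for every nonnegative measurable datum bounded by a multiple of $\vv^{-k}$, $k>5+\gamma$. If the datum has no vacuum regions and $k\ge15$, the classical solution is unique. No continuity of the datum is needed.

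In the presence of vacuum, uniqueness holds for rapidly decaying $W^{2,\infty}$ data, but it is false in general. For every $\alpha<1$ we construct a compactly supported $C^\alpha$ datum with two bounded classical solutions.
\end{abstract}
\maketitle

\section{Introduction}
Let $f(t,x,v)\ge0$ be a density of particles, with $t\ge0$ and $x,v\in\R^3$. The Landau equation reads
\begin{equation}\label{landau}
Yf=Q(f,f),\qquad f(0)=\fin,\qquad Y:=\partial_t+v\cdot\nabla_x,
\end{equation}
where
\[
Q(h,g)=\bar a:D_v^2g-\bar cg=\nabla_v\cdot(\bar a\nabla_vg-\bar bg)=\partial^2_{v_iv_j}(\bar a_{ij}g)-2\nabla_v\cdot(\bar bg).
\]
Here $\bar a=\bar a[h]$, $\bar b=\bar b[h]$ and $\bar c=\bar c[h]$ are the convolutions in $v$ of $h$ with
\[
a(z)=|z|^\gamma(|z|^2I-z\otimes z),\qquad b(z)=-2|z|^\gamma z,\qquad c(z)=-2(3+\gamma)|z|^\gamma .
\]
Throughout, $\gamma\in[0,1]$, $\vv=(1+|v|^2)^{1/2}$ and $\|h\|_k=\|\vv^kh\|_{L^\infty(\R^6)}$.

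A \emph{solution} on $[0,T]$ is a distributional solution $f\ge0$ such that $\sup_t\|f(t)\|_k<\infty$ for some $k>5+\gamma$, and $f(t)\to\fin$ in $L^2_{\rm loc}$ as $t\to0$. It is \emph{classical} if $f$, $\nabla_vf$, $D_v^2f$ and $Yf$ are continuous for $t>0$.

Chaturvedi \cite{Ch} proved local existence and uniqueness when $e^{d_0\vv}\fin$ lies in a weighted $H^{10}$ space. Our first theorem gives existence with no derivatives and with polynomial decay.

\begin{theorem}\label{t.ex}
Let $k>5+\gamma$, $\fin\ge0$ and $\|\fin\|_k\le M$. Then \eqref{landau} has a solution on $[0,T]$, $T=c_0(k,\gamma)/M$, with $\|f(t)\|_k\le2M$. If $\fin$ has a positive lower bound on some ball of $\R^6$, then $f$ is classical, and positive for $t>0$. If $\fin$ is continuous, then $f$ is continuous up to $t=0$.
\end{theorem}

This is the whole range of $k$ in which $\|f\|_k$ controls the coefficients, since the integral $\bar a[\vv^{-5-\gamma}]$ diverges. One would like to add that the solution is always unique. Our two main results show that this is true without vacuum, given enough decay, and false with vacuum.

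\begin{theorem}\label{t.un}
Let $k\ge15$, let $f$ be the solution of Theorem~\ref{t.ex}, and let $g$ be any classical solution on $[0,T']$ with the same datum.
\begin{enumerate}
\item[(a)] Suppose there are $\delta,r,R>0$ such that
\begin{equation}\label{nv}
\text{for each $x_0\in\R^3$ there is $|v_0|\le R$ with $\fin\ge\delta$ on $B_r(x_0)\times B_r(v_0)$.}
\end{equation}
Then $f=g$ for $t\le\min(T,T')$.
\item[(b)] Suppose instead that $e^{d_0\vv^{(2+\gamma)/3}}\fin\in W^{2,\infty}(\R^6)$ for some $d_0>0$. Then $f=g$ for $t\le\min(T,T',T_1)$, where $T_1>0$ depends only on this norm, $d_0$ and $\gamma$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t.non}
For every $\gamma\in[0,1]$ and $\alpha\in(0,1)$ there is a compactly supported $0\le\fin\in C^\alpha(\R^6)$, of arbitrarily small norm, for which \eqref{landau} has two classical solutions on $[0,1]$ that differ at a sequence of times tending to $0$. Both are continuous up to $t=0$, are positive for $t>0$, and satisfy $\sup_t\|f(t)\|_k<\infty$ for every $k$.
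\end{theorem}

By Sobolev embedding, the data of \cite{Ch} are covered by Theorem~\ref{t.un}(b).

\subsection{Related works}

\textbf{Existence.} For soft potentials, Henderson--Snelson--Tarfulea \cite{HST1,HST2} proved spreading of positivity and existence for bounded data with polynomial decay. For hard potentials, the closest result is due to Snelson--Taylor \cite{ST}. They allow bounded data, but require periodicity in $x$, stretched exponential decay and a lower bound on a ball. When $\gamma=1$ they also require \eqref{nv}.

Golding--Henderson--Silvestre \cite{GHS} proved an a priori bound for $\|f\|_k$, $k>5+\gamma$. They point out that no local theory with polynomial weights was available for $\gamma\in[0,1]$, and suggest that their bound could lead to one. So the a priori bound in Theorem~\ref{t.ex} is not new, although we include a short proof of the version we need.

\textbf{Uniqueness.} In \cite{ST}, uniqueness needs H\"older continuity, stretched exponential decay and \eqref{nv}. What happens without H\"older continuity or \eqref{nv} is left open there. Theorem~\ref{t.un}(a) removes the first assumption and weakens the second to polynomial decay. Theorem~\ref{t.non} shows that the third cannot be removed.

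For soft potentials, the H\"older assumption of \cite{HST2} was weakened by Henderson--Wang \cite{HW}. Wang \cite{Wa} recently reached uniformly continuous solutions with $k\ge44$. Alonso--Gualdani--Sun \cite{AGS} use norms of negative order, as we do, for continuous solutions of a viscous Landau equation. To our knowledge, Theorem~\ref{t.un}(a) is the first uniqueness result for the inhomogeneous Landau equation with large discontinuous data.

\textbf{Non-uniqueness.} We know of no earlier example for \eqref{landau}. For the hard-sphere Boltzmann equation, non-uniqueness of renormalized solutions is announced in \cite{OA}. The idea of hiding a choice at the infinitely fine end of a sequence of scales appears, for the Navier--Stokes equations, in the work of Coiculescu--Palasek \cite{CP}.

\subsection{Future directions} The following questions are not settled here.
\begin{enumerate}
\item \textbf{The regularity threshold with vacuum.} It lies between Lipschitz and $W^{2,\infty}$.
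\item \textbf{Decay needed for uniqueness.} The exponent $15$ is not optimized, and we do not reach $k>5+\gamma$ in Theorem~\ref{t.un}(a). We do not know if polynomial decay suffices in (b).
\item \textbf{Smoothing for all data.} Without a lower bound on a ball we obtain only a distributional solution.
\end{enumerate}

\subsection{Paper organization} Section~\ref{s.idea} describes the ideas informally, and Section~\ref{s.not} collects notation and quoted results. Section~\ref{s.coef} bounds the coefficients. Sections~\ref{s.app}, \ref{s.en} and~\ref{s.cas} contain the estimates for existence, uniqueness and non-uniqueness. The theorems are deduced in Section~\ref{s.put}.

\section{Difficulties and proof strategy}\label{s.idea}

\subsection{The moment loss}
The term $-\bar cf$ grows like $2(3+\gamma)\rho\vv^\gamma f$, where $\rho=\int f\,dv$. On the barrier $\vv^{-k}$, the diffusion contributes the factor $-2k\rho\vv^\gamma$. The same $\rho$ appears in both, so their sum has a good sign even near vacuum. The remainder is bounded because $\gamma\le1$.

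\subsection{Discontinuous data}
The difference $w$ of two solutions is forced by $\nabla_v\cdot(\bar a[w]\nabla_vf)$. For bounded data one can only expect $|\nabla_vf|^2\lesssim1/t$, which just defeats Gr\"onwall's inequality. But $\bar a[w]$ is a velocity average of $w$. We prove a Hardy inequality for such averages, which absorbs the factor $1/t$ with a constant that is small on short time intervals.

\subsection{How vacuum destroys uniqueness}
We use infinitely many packets of particles, each very thin in the $x_1$ and $v_1$ directions. The velocities in one packet are nearly equal. Since $a(0)=0$, a packet hardly interacts with itself.

Packet $n$ is focused in $x_1$ at time $t_n=2^{-n}$, when it crosses packet $n+1$. It then fans out, and crosses packet $n-1$ at time $t_{n-1}$. We cut a narrow notch in the fan, aimed at the focus of packet $n-1$.

If notch $n+1$ is empty, packet $n$ passes through it without collisions, and notch $n$ stays empty. If notch $n+1$ is partly filled, packet $n$ diffuses at its focus, and this partly fills notch $n$. There is no first crossing, so both alternatives are compatible with the same datum.

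\section{Notations and tools}\label{s.not}
We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ if also $B\lesssim A$. We fix an even smooth $\zeta:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. The symmetric matrix $G(v)$ and the weight $W$ are defined by
\[
G(v)\xi\cdot\xi=\vv^\gamma(|\xi|^2+|v\times\xi|^2),\qquad W=W_{m,x_0}=\frac{\vv^{m+4}}{(\vv^2+|x-x_0|^2)^2}.
\]
Note that $|v\cdot\nabla_xW|+|\nabla_vW|\lesssim W$ and $\int W\,dx\approx\vv^{m+3}$.

\textbf{Linear equations.} Consider a linear, possibly degenerate, parabolic equation whose coefficients and datum have bounded continuous spatial derivatives of all orders. It has a unique solution with the same property (Oleinik; see \cite[\S3.2]{SV}). The substitution $x\mapsto x+tv$ allows $Y$ in place of $\partial_t$.

\textbf{Averaging} \cite{DLM}. Suppose $Yg_j=\sum_{|\beta|\le2}\partial_v^\beta g_{j,\beta}$, with $g_j$ and $g_{j,\beta}$ bounded in $L^2_{\rm loc}$. Then $\int g_j\psi(v)\,dv$ is precompact in $L^2_{\rm loc}$ for each $\psi\in C_c(\R^3)$.

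\textbf{Interior regularity.} Let $Q_r=(-r^2,0]\times B_{r^3}\times B_r$. Let $g$ be a smooth solution of $Yg=A:D_v^2g+qg$ in $Q_1$, with $A$ uniformly elliptic and $A,\nabla_vA,q$ bounded. Then for some $\theta>0$ \cite{GIMV},
\begin{equation}\label{dg}
\|g\|_{C^\theta(Q_{1/2})}\lesssim\|g\|_{L^\infty(Q_1)}.
\end{equation}
Suppose also that $A,q$ are bounded in $L^\infty_tC_x^{\theta}C_v^{3\theta}$, with $3\theta<1$. Then \cite[Theorem 1.1]{HW} and interpolation give
\begin{equation}\label{sch}
\|g\|_{L^\infty_{t,x}C_v^{2,3\theta}(Q_{1/2})}\lesssim\|g\|_{L^\infty(Q_1)}.
\end{equation}
The constants involve no regularity of the coefficients in time.

\textbf{Backward paths.} Let $Yf=A:D_v^2f+qf$ hold classically, with $f$, $A\ge0$ and $q\ge0$ continuous up to $t=0$. A \emph{path} from $z=(t,x,v)$ is a process $Z_s=(s,X_s,V_s)$, run with $s$ decreasing from $t$, such that $Z_t=z$, $dX_s/ds=V_s$, and $V$ is a continuous martingale whose covariation grows at rate $2A(Z_s)$. We always stop it on leaving a bounded set. It exists because $A$ is continuous \cite[\S6.1]{SV}. For stopping times $\sigma$, It\^o's formula gives
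\begin{equation}\label{fk}
f(z)=\E\Big[f(Z_\sigma)\exp\int_\sigma^tq(Z_s)\,ds\Big].
\end{equation}
To justify it, mollify $f$ using the translations $f(t+t',x+x'+tv',v+v')$, which commute with $Y$ and $\nabla_v$.

We use two standard facts about a continuous martingale $\M$ started at $0$ \cite{RY}. It is a Brownian motion evaluated at its quadratic variation $[\M]$, and
\begin{equation}\label{bern}
\mathbb P\big(\sup|\M|\ge L,\ [\M]\le B\big)\le2e^{-L^2/(2B)}.
\end{equation}

\section{Estimates for the coefficients}\label{s.coef}
In this section $h=h(v)\ge0$, $\rho=\int h$ and $\mm=\int\vv^{2+\gamma}h$.

\begin{lemma}\label{l.coef}
As quadratic forms, $0\le\bar a\lesssim\mm G$ and $\pm\partial_{v_l}\bar a\lesssim\mm G$. Also $|D_v^j\bar a|\lesssim\mm\vv^{2+\gamma-j}$ for $j\le2$. If $h\ge\delta$ on $B_r(v_0)$ with $|v_0|\le R$, then $\bar a\ge c_1(\delta,r,R)\,G$.
\end{lemma}
\begin{proof}
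Put $z=v-v_*$. Then $a(z)\xi\cdot\xi=|z|^\gamma|z\times\xi|^2$, and the gradient of this function is at most $3|z|^\gamma|z\times\xi||\xi|$. The upper bounds follow from $|z\times\xi|\le|v\times\xi|+|v_*||\xi|$ and homogeneity.

For the lower bound, choose $B_{r/4}(\tilde v)\subset B_r(v_0)$ on which $|z|\gtrsim\vv$. The mean of $|z\times\xi|^2$ on this ball is comparable to $|(v-\tilde v)\times\xi|^2+r^2|\xi|^2\gtrsim|v\times\xi|^2+|\xi|^2$.
\end{proof}

\begin{lemma}\label{l.sign}
For $\ell,m\ge3+\gamma$,
\[
Q(h,\vv^{-\ell})\le C_\ell\,\mm\vv^{-\ell},\qquad \bar a:D_v^2W+2\bar b\cdot\nabla_vW-\bar cW\le C_m\,\mm W.
\]
\end{lemma}
\begin{proof}
For $0\le s\le3$ we have $\big||z|^s-\vv^s\big|\lesssim\vv^{(s-1)_+}\jap{v_*}^s$. Also $z\cdot v=|z|^2+z\cdot v_*$. Since $\gamma\le1$, it follows that
\[
\frac{\tr\bar a}{\vv^2}=2\rho\vv^\gamma+O(\mm),\quad\frac{\bar b\cdot v}{\vv^2}=-2\rho\vv^\gamma+O(\mm),\quad-\bar c=2(3+\gamma)\rho\vv^\gamma+O(\mm).
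\]
By Lemma~\ref{l.coef}, $\bar av\cdot v\lesssim\mm\vv^{2+\gamma}$. Any positive smooth function $\psi$ of $\vv$ satisfies
\begin{equation}\label{rad}
\nabla_v\psi=\lambda\vv^{-2}\psi\,v,\qquad D_v^2\psi=\big(\lambda\vv^{-2}I+\lambda'\vv^{-4}v\otimes v\big)\psi
\end{equation}
for some scalar functions $\lambda,\lambda'$. For $\psi=\vv^{-\ell}$ we have $\lambda=-\ell$, and for $\psi=W$ we have $m\le\lambda\le m+4$. In both cases $\lambda'$ is bounded. So both expressions in the lemma equal $\big(2(3+\gamma-|\lambda|)\rho\vv^\gamma+O(\mm)\big)\psi$.
\end{proof}

\section{Set-up and bounds for an approximate equation}\label{s.app}
Fix $k>5+\gamma$ and $\fin\ge0$ with $\|\fin\|_k\le M$. For small $\eps>0$, let $\fin^\eps$ be $\zeta(\eps|v|)$ times a mollification of $\fin$ at scale $\eps$. Let $\chi=\jap{\eps v}^{-3}$, and let $\varphi_\eps$ be a smooth probability density supported in $(\eps/2,\eps)$. We solve
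\begin{equation}\label{app}
Yf^\eps=\chi Q(h^\eps,f^\eps),\qquad f^\eps(0)=\fin^\eps,\qquad h^\eps(t)=\int_0^t\varphi_\eps(s)f^\eps(t-s)\,ds.
\end{equation}
Write $A=\chi\bar a[h^\eps]$ and $q=-\chi\bar c[h^\eps]$.

On successive time steps of length $\eps/2$, this is a linear equation with smooth bounded coefficients. The same is true of the equation for $e^{L\vv}f^\eps$, for any $L$. Hence $f^\eps\ge0$ exists and is smooth, and its derivatives decay faster than any exponential in $v$, uniformly in $x$.

As long as $\|h^\eps\|_k\le2M$, Lemma~\ref{l.sign} and the maximum principle give $\|f^\eps(t)\|_k\le\frac32Me^{CMt}$. By induction on the steps,
\begin{equation}\label{apriori}
\|f^\eps(t)\|_k\le2M\qquad\text{for }t\le T:=c_0/M.
\end{equation}
Constants in this section may depend on $k$ and $M$, but not on $\eps$.

The use of paths in the next lemma follows \cite{HST1}. Moving by short steps in $x$ lets us include $\gamma=1$.

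\begin{lemma}\label{l.pos}
Let $\fin\ge\delta$ on $B_r(0)\times B_r(v_0)$ with $|v_0|\le R$, and let $\mathcal K\subset(0,T]\times\R^6$ be compact. There is $c_2>0$, depending only on $\mathcal K,\delta,r,R,k,M$, such that for $\eps\le c_2$ we have $f^\eps\ge c_2$ on $\mathcal K$ and on $[0,T]\times B_{r/2}(0)\times B_{r/2}(v_0)$.
\end{lemma}
\begin{proof}
If $t_*$ is small, a path from $[0,t_*]\times B_{r/2}(0)\times B_{r/2}(v_0)$ ends in $B_{3r/4}(0)\times B_{3r/4}(v_0)$ with probability at least $\frac12$. By \eqref{fk}, $f^\eps\ge\delta/2$ on the first set.

For the rest it suffices to consider a sequence $f_j$ of solutions of \eqref{app}, with $\eps_j\to0$, admissible data, and convergent centres $v_0$. Let $\mathcal G\subset(0,T]\times\R^6$ be the set of points having a neighbourhood on which the $f_j$, for large $j$, have a common positive lower bound. We show that $\mathcal G$ is everything.

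\emph{Spreading in $v$.} Let $(t,x,\tilde v)\in\mathcal G$ and $v\in\R^3$. By Lemma~\ref{l.coef}, $A$ is uniformly elliptic near $(t,x)$ for bounded velocities. Let $\phi(s)$ move linearly from $v$ to $\tilde v$ as $s$ decreases from $t$ by a small fixed amount. Fix a small $\varrho>0$, and consider a path from a point near $(t,x,v)$.

The process $u=(\varrho^2-|V_s-\phi(s)|^2)^2$ has drift at least $C^{-1}|V_s-\phi(s)|^2-C\sqrt u\ge-Ku$, for large $K$, until it vanishes. So $e^{K(t-s)}u$ is a submartingale, and $V$ stays within $\varrho$ of $\phi$ with probability bounded below. By \eqref{fk}, $(t,x,v)\in\mathcal G$. Thus $\mathcal G=\Omega\times\R^3$.

\emph{Spreading in $x$.} Suppose $\{t\}\times\overline B_\varrho(x)\subset\Omega$. Let $0<s\le\min(\varrho,T-t)$, $|\tilde x-x|\le2\varrho$ and $v=(\tilde x-x)/s$. Consider a path from a point near $(t+s,\tilde x,v)$. By Chebyshev's inequality, its velocity changes by $\varrho/(2s)$ before time $t$ is reached with probability at most
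\[
Cs(\varrho/s)^3(\varrho/s)^{-2}=C\varrho.
\]
Fix $\varrho<r/2$ with $C\varrho\le\frac12$. With probability at least $\frac12$ the path then arrives in the compact set $\{t\}\times\overline B_\varrho(x)\times\overline B_{3\varrho/s}\subset\mathcal G$. Hence $(t+s,\tilde x)\in\Omega$.

So a ball in $\Omega$ of radius at least $\varrho$ grows by $\varrho$ in any time $s\le\varrho$. Since $(0,t_*)\times\overline B_\varrho(0)\subset\Omega$, we conclude that $\Omega=(0,T]\times\R^3$.
\end{proof}

\begin{lemma}\label{l.reg}
Suppose $16\eps\le t_0\le T$ and $\bar a[h^\eps]\ge c_1G$ on $[t_0/2,t_0]\times B_2(x_0)\times\R^3$. On compact subsets of $[\frac78t_0,t_0]\times B_{1/2}(x_0)\times\R^3$, the function $f^\eps$ is bounded in $C^\theta$ and in $L^\infty_{t,x}C_v^{2,\theta}$ for some $\theta>0$, uniformly in $\eps$. Moreover
\[
|\nabla_vf^\eps(t_0,x_0,v)|\le C(k,M,c_1)\,\chi^{-1/2}t_0^{-1/2}\vv^{3/2-k}.
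\]
\end{lemma}
\begin{proof}
We use a version of the rescaling in \cite{CSS}. Take $t_1\in[\frac34t_0,t_0]$, $x_1\in B_1(x_0)$ and $v_1\in\R^3$. Put $R=\jap{v_1}$, $L=(\chi G)(v_1)^{1/2}$ and $r=c_3t_0^{1/2}R^{-3/2}$, with $c_3$ small. Then $|L|\le R^{3/2}$ and $|L^{-1}|\le\chi(v_1)^{-1/2}\le R^{3/2}$. Define on $Q_1$
\[
g(s,y,w)=f^\eps(t_1+r^2s,\ x_1+r^2sv_1+r^3Ly,\ v_1+rLw).
\]
It satisfies $g\lesssim R^{-k}$ and $Yg=\tilde A:D_w^2g+r^2qg$, where $\tilde A=L^{-1}AL^{-1}$.

We have $r|L|\le1$, and $\chi G$ changes by a bounded factor on unit balls. By Lemma~\ref{l.coef}, $\tilde A$ is uniformly elliptic and $\tilde A,\nabla_w\tilde A,r^2q$ are bounded. So is $\nabla_w(r^2q)$, because $|\nabla_v\bar c|\lesssim1$ by \eqref{apriori}. Now \eqref{dg} gives the H\"older bound. For $t\in[\frac34t_0,t_0]$ and $x,\tilde x\in B_1(x_0)$ it also gives
\[
|f^\eps(t,x,v)-f^\eps(t,\tilde x,v)|\lesssim\vv^{-k}\min\big(1,\vv^6t_0^{-3/2}|x-\tilde x|\big)^\theta.
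\]
Decrease $\theta$ so that $6\theta<\min(1,k-5-\gamma)$. Then for $t\ge\frac{13}{16}t_0$,
\[
\int\vv^{2+\gamma}|h^\eps(t,x,v)-h^\eps(t,\tilde x,v)|\,dv\lesssim\big(t_0^{-3/2}|x-\tilde x|\big)^\theta.
\]
Now let $t_1\ge\frac78t_0$ and $x_1\in B_{1/2}(x_0)$. We have $r^3|L|\le t_0^{3/2}$, and $\pm\bar a[h]\le\bar a[|h|]$ for any $h$. So Lemma~\ref{l.coef} shows that $\tilde A$ and $r^2q$ are bounded in $C_y^\theta$. Thus \eqref{sch} applies. Finally, $|\nabla_vf^\eps|\le r^{-1}|L^{-1}||\nabla_wg|$.
\end{proof}

The next lemma combines the asymmetric weights of \cite{Ch} with Oleinik's inequality for nonnegative matrices.

\begin{lemma}\label{l.w2}
Let $\Lambda=\vv^{(2+\gamma)/3}$ and $e^{d_0\Lambda}\fin\in W^{2,\infty}$. There is $T_1>0$, depending only on this norm, $d_0$ and $\gamma$, such that $f^\eps+|D_v^2f^\eps|\lesssim e^{-d_0\Lambda/2}$ for $t\le T_1$.
\end{lemma}
\begin{proof}
Drop $\eps$ and write $\partial=\partial_x^\alpha\partial_v^\beta$. Let $T_1=d_0/(2\kappa)$, with $\kappa$ chosen below, and $m_j=\Lambda^{-j}e^{(d_0-\kappa t)\Lambda}$. Summing over $|\alpha|+|\beta|\le2$, set
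\[
\mathcal Z=\sum m_{|\alpha|}^2(\partial f)^2,\qquad\mathcal D=\sum m_{|\alpha|}^2A\nabla_v\partial f\cdot\nabla_v\partial f.
\]
Take $N\ge1$, independent of $\eps$, with $\mathcal Z(0)\le N^2$. We prove $\mathcal Z\le N^2$ by induction on the time steps. On the current step, the induction hypothesis gives $|\partial A|\lesssim N\vv^{2+\gamma-|\beta|}$ and $|\partial q|\lesssim N\vv^\gamma\le N\Lambda$.

Let $\mathcal L=Y-A:D_v^2$. For $\psi=m_j^2$, \eqref{rad} holds with $-4\le\lambda\lesssim\vv$ and $|\lambda'|\lesssim\vv^2$. Hence $\mathcal L\psi\le(CN-2\kappa)\Lambda\psi$ and $A\nabla_v\psi\cdot\nabla_v\psi\lesssim N\Lambda\psi^2$. By Cauchy--Schwarz,
\[
\mathcal L\mathcal Z\le(CN-2\kappa)\Lambda\mathcal Z-\mathcal D+2\sum m_{|\alpha|}^2\,\partial f\,\mathcal L\partial f.
\]
Differentiating $\mathcal Lf=qf$ produces three kinds of terms in the last sum.

\emph{Terms from $q$ and from transport.} These are $O(N\Lambda\mathcal Z)$, because $m_j=\Lambda m_{j+1}$.

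\emph{Two derivatives on $A$.} If $j$ of them are in $x$, the term is $O(N\vv^{\gamma+j}\Lambda^{-j}\mathcal Z)$. This is $O(N\Lambda\mathcal Z)$ for $j=0,1,2$.

\emph{One derivative on $A$.} A function $\phi\ge0$ on $[-r,r]$ satisfies $\phi'(0)^2\lesssim\phi(0)(\sup|\phi''|+r^{-2}\phi(0))$. Apply this to $A\xi\cdot\xi$ with $\xi=e_i\pm e_j$, where $(e_i)$ is an eigenbasis of $A$ at the given point. Take $r=\infty$ in the $x$ directions and $r=\vv/2$ in the $v$ directions. For symmetric $B$ we get
\[
|\partial_{x_l}A:B|^2\lesssim N\Lambda^3\tr(BAB),\qquad|\partial_{v_l}A:B|^2\lesssim N\Lambda\tr(BAB).
\]
We use this with $B=D_v^2\partial'f$, where $\partial'$ is the remaining derivative, if any. In the first case $\tr(BAB)\le\mathcal D/(\Lambda m_{|\alpha|})^2$, and in the second $\tr(BAB)\le\mathcal D/m_{|\alpha|}^2$. So these terms are $O\big((N\Lambda\mathcal Z\mathcal D)^{1/2}\big)$.

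Altogether $\mathcal L\mathcal Z\le(C'N-2\kappa)\Lambda\mathcal Z$. Take $\kappa=C'N$ and apply the maximum principle to the bounded function $\mathcal Z$.
\end{proof}

\begin{proposition}\label{p.lim}
Let $f_j$ solve \eqref{app} with $\eps_j\to0$, for nonnegative data that satisfy $\|\cdot\|_k\le M$ and converge uniformly to $\fin$. A subsequence converges weakly-$*$ to a solution $f$ of \eqref{landau} on $[0,T]$. If the data have a common positive lower bound on a fixed ball, then $f_j,\nabla_vf_j,D_v^2f_j$ converge locally uniformly for $t>0$, and $f$ is classical and positive there.
\end{proposition}
\begin{proof}
By \eqref{apriori} and the equation, a subsequence satisfies $f_j(t)\rightharpoonup f(t)$ for all $t$, with $f$ weakly continuous and $f(0)=\fin$. Since $k>5+\gamma$, the tails of the convolutions are uniformly small. The averaging lemma therefore gives $\bar a[f_j]\to\bar a[f]$ and $\bar b[f_j]\to\bar b[f]$ in $L^2_{\rm loc}$. Convolution in time preserves these limits. So we can pass to the limit in the third form of $Q$.

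We also have $Y(f_j^2)\le\chi Q(h_j,f_j^2)+qf_j^2$. This gives $\int\psi f(t)^2\le\int\psi\fin^2+C_\psi t$ for $0\le\psi\in C_c^\infty(\R^6)$. With weak continuity, it follows that $f(t)\to\fin$ in $L^2_{\rm loc}$.

The last assertion follows from Lemmas~\ref{l.pos}, \ref{l.coef} and~\ref{l.reg}, the Arzel\`a--Ascoli theorem and interpolation in $v$. The coefficients of $f$ are continuous by dominated convergence, so $Yf$ is continuous.
\end{proof}

\section{Energy estimates}\label{s.en}
In this section $g$ is a classical solution on $[0,\tau]$, and $\bar a=\bar a[g]$. Constants may depend on upper bounds for $g$ and $\tau$, but not on $x_0$.

\begin{lemma}\label{l.en}
Let $w$ have the regularity of a classical solution, with $w_+\lesssim\vv^{-\ell}$ and $w(t)\to w(0)$ in $L^2_{\rm loc}$. Suppose
\[
Yw\le Q(g,w)+S+\nabla_v\cdot J.
\]
If $J\ne0$, assume also $\bar a\gtrsim I$. Then for $3+\gamma\le m<2\ell-6-\gamma$,
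\[
\sup_{t\le\tau}\int Ww_+^2+\int_0^\tau\!\!\int W\bar a\nabla_vw_+\cdot\nabla_vw_+\lesssim\int Ww_+^2(0)+\int_0^\tau\!\!\int W(S^2+|J|^2).
\]
\end{lemma}
\begin{proof}
By the chain rule,
\[
Y(w_+^2)+2\bar a\nabla_vw_+\cdot\nabla_vw_+\le Q(g,w_+^2)-\bar cw_+^2+2w_+(S+\nabla_v\cdot J).
\]
Integrate against $W\zeta(|v|/L)\zeta(|x|/L')$, starting from a small positive time. By Lemma~\ref{l.sign}, the transport term and the first two terms on the right contribute at most $C\int Ww_+^2$, apart from terms with derivatives of the cut-offs. Those from the $x$ cut-off vanish as $L'\to\infty$. Those from the $v$ cut-off are $O\big(\int_{|v|\ge L}\vv^{\gamma+m+3-2\ell}dv\big)$, which tends to $0$.

Integrate the $J$ term by parts. Then use Young's and Gr\"onwall's inequalities, and let the starting time tend to $0$.
\end{proof}

\begin{lemma}\label{l.comp}
For every $\ell\ge3+\gamma$ we have $\|g(t)\|_\ell\le e^{C_\ell t}\|g(0)\|_\ell$. If $g(0)$ satisfies \eqref{nv}, then $\bar a\gtrsim G$ on a time interval whose length depends only on $\delta,r,R$ and the upper bound for $g$.
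\end{lemma}
\begin{proof}
Apply Lemma~\ref{l.en} with $m=3+\gamma$, $S=0$ and $J=0$. For the first claim take $w=g-e^{C_\ell t}\|g(0)\|_\ell\vv^{-\ell}$ and use Lemma~\ref{l.sign}. The decay condition holds because $w_+\le g$.

For the second take $w=\psi-g$, where
\[
\psi=\delta\big(1-Kt-r^{-2}|x-tv-x_0|^2-r^{-2}|v-v_0|^2\big).
\]
For large $K$ we have $Y\psi\le Q(g,\psi)$ on $\{\psi>0\}$, which is the only place where the inequality is used. Hence $g\ge\psi$. So $g(t,x_0,\cdot)\ge\delta/2$ on $B_{r/2}(v_0)$ for small $t$, and Lemma~\ref{l.coef} applies.
\end{proof}

The following Hardy inequality is the key to Theorem~\ref{t.un}(a). Its proof uses the Fourier method familiar from hypoelliptic estimates such as \cite{Bo}.

\begin{lemma}\label{l.hardy}
If $\tau\le1$ and $u(t)\to0$ in $L^2(\R^6)$ as $t\to0$, then
\[
\int_0^\tau\|u\|_{L^2_xH_v^{-1}}^2\frac{dt}t\lesssim\tau^{1/3}\int_0^\tau\big(\|u\|_{L^2_xH_v^1}^2+\|Yu\|_{L^2_xH_v^{-1}}^2\big)\,dt.
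\]
\end{lemma}
\begin{proof}
Take the Fourier transform in $(x,v)$. Fix $(\xi,\eta_0)$ and put $\eta(t)=\eta_0-t\xi$ and $\phi(t)=\hat u(t,\xi,\eta(t))$. For almost every $(\xi,\eta_0)$ we have $\phi(0)=0$ and $\phi'=\widehat{Yu}(t,\xi,\eta(t))$. Let
\[
\mathcal E=\int_0^\tau\big(\jap\eta^2|\phi|^2+\jap\eta^{-2}|\phi'|^2\big)\,dt.
\]
On the one hand, $|\phi(t)|^2\le2\int|\phi||\phi'|\le\mathcal E$. On the other,
\[
|\phi(t)|^2\le\mathcal E\int_0^t\jap{\eta(s)}^2ds\le2\mathcal E\big(t\jap{\eta(t)}^2+t^3|\xi|^2\big).
\]
Since $\min(1,t^3|\xi|^2)\le t|\xi|^{2/3}$, we get $|\phi|^2\lesssim\mathcal Et(\jap\eta^2+|\xi|^{2/3})$. Also $\int_0^\tau\jap\eta^{-2}dt\le\min(\tau,\pi/|\xi|)$. Therefore
\[
\int_0^\tau\jap\eta^{-2}|\phi|^2\frac{dt}t\lesssim\mathcal E\big(\tau+|\xi|^{2/3}\min(\tau,|\xi|^{-1})\big)\lesssim\tau^{1/3}\mathcal E.
\]
Integrate in $(\xi,\eta_0)$.
\end{proof}

\section{A cascade of packets}\label{s.cas}

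\subsection{The data}
Write $x=(x_1,x')$ and $v=(v_1,v')$, with $x',v'\in\R^2=\mathbb C$. Fix $p\ge1200$ and set
\[
t_n=2^{-n},\quad\tau_n=t_n^{100},\quad\delta_n=t_n^{200},\quad\nu_n=t_n^p,\quad H_n=\frac{t_n^{-8}\nu_n}{\tau_n\delta_n^2}=t_n^{p-508}.
\]
In the $x'$ plane, packet $n$ travels along the line
\[
y_n(t)=i^n(t-\omega t_n),\qquad\omega=(6-2i)/5.
\]
Let $e_n=i^n(1-i)/\sqrt2$, so that $e_{n+1}\perp e_n$ and $e_{n+2}=-e_n$. For all $t$,
\begin{equation}\label{geom}
y_n(t)-y_{n+1}(t)=\sqrt2\,(t-t_n)e_n,\qquad|y_n(t)-y_{n+j}(t)|\ge t_n/20\quad(j\ge2).
\end{equation}
The identity follows from $\omega(1-i/2)=1-i$. For the inequality, $\omega$ is at distance at least $2/5$ from each set $\R(1-i^j)$, while $|\omega|2^{-j}<1/3$.

Under free transport, the rescaled $x_1$ position at time $t_n$ is
\[
\xi_n=\frac{x_1+(t_n-t)v_1}{t_n\nu_n}.
\]
We have $Y\xi_n=0$ and
\begin{equation}\label{xi}
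2^{p+1}\xi_{n-1}=\xi_n+v_1/\nu_n.
\end{equation}
Define
\begin{gather*}
E_n(t,x,v)=e^{-\xi_n^2}\,\zeta(t_n\xi_n)\,\zeta\Big(\frac{|x'-y_n(t)|}{\tau_n}\Big)\,\zeta\Big(\frac{|v'-i^n|}{\delta_n}\Big),\\
F_n^*=H_nE_n\,\zeta(t_n^{12}v_1/\nu_n)\big|_{t=0},\qquad F_n=F_n^*\,\big(1-\zeta(t_n^2\xi_{n-1})\big)\big|_{t=0}.
\end{gather*}
The last factor is the notch. For $N>n_0$ we consider two smooth data:
\[
\text{\emph{unseeded}: }\ \sum_{n=n_0}^NF_n,\qquad\qquad\text{\emph{seeded}: }\ \sum_{n=n_0}^{N-1}F_n+F_N^*.
\]
Let $f$ be the solution given by Theorem~\ref{t.ex}, with $k=7$, for either one. (The proof of that theorem uses only Sections~\ref{s.coef} and~\ref{s.app}.) For large $n_0$ we may take $T=1$. By Lemma~\ref{l.comp}, $\|f(t)\|_\ell\le C_\ell$ for all $\ell$.

\textbf{Conventions.} Below, $n_0\le n\le N$. Constants depend on $p,\gamma,\zeta$, but never on $n,n_0,N$. The index $n_0$ is large in terms of these constants.

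A quantity is \emph{negligible} if it is $O(t_n^j)$ for every $j$. A property holds for a \emph{typical} path if it fails with negligible probability. By \eqref{bern}, a martingale whose quadratic variation is typically $O(B)$ typically moves by at most $t_n^{-1/10}\sqrt B$. Paths are stopped if $|V_s-v|$ reaches $1$.

Along a path, $\xi_m$ is a martingale whose quadratic variation grows at rate
\begin{equation}\label{rate}
2\bar a_{11}(Z_s)\,\frac{(s-t_m)^2}{t_m^2\nu_m^2}.
\end{equation}

\subsection{Confinement}
Packets $n$ and $n+1$ cross during $I_n=[s_n,t_n+5\tau_n]$, where $s_n=t_n-5\tau_n$. Set
\begin{align*}
U_n&=\{(t,x):t\le3t_n,\ |x'-y_n(t)|\le t_n/100\},\\
P_n&=\{(t,x,v):t\le3t_n,\ |x'-y_n(t)|\le3\tau_n,\ |v'-i^n|\le3\delta_n,\ |v_1|\le3t_n^{-12}\nu_n\}.
\end{align*}
We take $P_m=\emptyset$ if $m\notin[n_0,N]$, and put $\rho_m(t,x)=\int f\mathbf 1_{P_m}\,dv$.

\begin{lemma}\label{l.conf}
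For $(t,x)\in U_n$, the function $\vv^7f$ is negligible outside $P_{n-1}\cup P_n\cup P_{n+1}$. On $P_n$ we have $f\lesssim H_n$. A typical path from a point of $P_n$ has the following properties.
\begin{enumerate}
\item[(a)] $(X'_s-y_n(s))/\tau_n$ and $(V'_s-i^n)/\delta_n$ move by $O(t_n^{100})$, and $V^1_s/\nu_n$ moves by at most $t_n^{-11}$. Also $\bar c(Z_s)=O(H_n)$.
\item[(b)] $\bar a_{11}(Z_s)=(2^{1+\gamma/2}+O(t_n))\big(\mathbf 1_{I_n}\rho_{n+1}+\mathbf 1_{I_{n-1}}\rho_{n-1}\big)(s,X_s)+O(t_n^{200}\nu_n^2)$.
\item[(c)] $\xi_n(Z_s)$ moves by $O(t_n^{88})$ during $[0,s_{n-1}]$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Step 1: distant packets.} Let $(t,x)\in U_n$. If $|v|\ge t_n^{-1/100}$, then $\vv^7f$ is negligible. Otherwise $\bar a$ and $\bar c$ are $O(t_n^{-3/100})$ along the path. So the exponential in \eqref{fk} is at most $2$, and $V$ typically moves by at most $t_n^{1/3}$. If such a path ends in the support of $F_m^*$, then
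\[
|v-(0,i^m)|\le3\delta_m+t_n^{1/3},\qquad|x'-y_m(t)|\le2\tau_m+3t_n(3\delta_m+2t_n^{1/3}).
\]
This gives $|y_m(t)-y_n(t)|\le\max(t_m,t_n)/50$. By \eqref{geom} we have $|m-n|\le1$, and $(t,x,v)$ lies in
\[
\mathcal B_m=\{t\le3t_m,\ |x'-y_m(t)|\le t_m^{5/4},\ |v-(0,i^m)|\le t_m^{1/4}\}.
\]
As with $P_m$, we take $\mathcal B_m=\emptyset$ if there is no packet $m$. Three consecutive sets $\mathcal B_m$ are disjoint. By \eqref{fk}, $\vv^7f$ is negligible over $U_n$ outside $\mathcal B_{n-1}\cup\mathcal B_n\cup\mathcal B_{n+1}$, and $f\le3H_n$ on $\mathcal B_n$.

\emph{Step 2: the primed variables.} A typical path from $\mathcal B_n$ stays over $U_n$. By Step 1, applied to $n$ and its neighbours, $\bar a$ and $\bar c$ are $O(H_n)$ along it. So $V$ typically moves by at most $\sqrt{H_n}\le t_n^{300}$. This proves (a), except for the bound on $V^1$.

Let $P_n(j)$ be defined as $P_n$, with $j$ in place of $12$. We have also shown that, for $j=p-200$,
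\begin{equation}\label{Pj}
f\text{ is negligible on }\mathcal B_n\setminus P_n(j),\quad\text{for all }n.
\end{equation}

\emph{Step 3: the variable $v_1$.} Assume \eqref{Pj} for some $j\in[12,p-200]$. Each of the three packets over $U_n$ then has density
\[
O(H_n\delta_n^2t_n^{-j}\nu_n)=O(t_n^{-8-j}\nu_n^2/\tau_n).
\]
A typical path from $P_n(j)$ keeps $|X'_s-y_n(s)|\le4\tau_n$. By \eqref{geom}, $(s,X_s)$ meets the projection of $P_{n+1}(j)$ only during $I_n$, and that of $P_{n-1}(j)$ only during $I_{n-1}$.

The kernel $a_{11}(V_s-v_*)=|V_s-v_*|^\gamma|V'_s-v'_*|^2$ equals $2^{1+\gamma/2}+O(\delta_n)$ on these two packets. It is $O(\delta_n^2)$ on packet $n$. So $V^1$ has quadratic variation $O(t_n^{-8-j}\nu_n^2)$, and typically moves by at most $t_n^{-5-j/2}\nu_n$.

Hence \eqref{Pj} holds with $\max(12,5+j/2)$ in place of $j$. After a number of repetitions depending only on $p$, we reach $j=12$. The same computation with $j=12$ gives (b) and the rest of (a).

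Finally, by (b) and \eqref{rate}, the quadratic variation of $\xi_n$ on $[0,s_{n-1}]$ is $O(t_n^{-22}\tau_n^2)=O(t_n^{178})$. This gives (c).
\end{proof}

Along a typical path from $z\in P_n$ with $t\le s_{n-1}$, the function $E_n$ therefore changes by $O(t_n^{88})$. For such $z$, \eqref{fk} becomes
\begin{equation}\label{main}
f(z)=H_n\big(E_n(z)\pi_n(z)+O(t_n^{88})\big),
\end{equation}
where
\[
\pi_n(z)=\E\Big[\zeta(t_n^{12}V^1_0/\nu_n)\,\big(1-\zeta(t_n^2\xi_{n-1}(Z_0))\big)\Big]\in[0,1].
\]
Stopped paths contribute zero to $\pi_n$. For the seeded packet $n=N$, the second factor is omitted.

The state of a packet is read off in its notch, just before the second crossing. Let
\[
\Sigma_n=\{z\in P_n:t=s_{n-1},\ E_n(z)>0,\ |\xi_{n-1}|\le t_n^{-2}/2\}.
\]
Call packet $n$ \emph{off} if $\pi_n\le t_n^{88}$ on $\Sigma_n$. Call it \emph{on} if $\pi_n\ge t_n$ at all points of $\Sigma_n$ in the band
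\begin{equation}\label{band}
|(x'-y_n(t))\cdot e_{n+1}|\le\tau_{n+1}/4.
\end{equation}

\subsection{Passing the state to the next packet}
During a crossing, the larger packet $n$ scatters packet $n+1$ strongly in $v_1$. The next lemma shows that this does not change the order of magnitude of the density $\rho_{n+1}$.

\begin{lemma}\label{l.emit}
Let $n<N$, $t\in I_n$ and $|x_1|\le5\nu_n$. Put $D=\tau_n\nu_n^{-2}\rho_{n+1}(t,x)$. Then $D\lesssim t_n^{-8}$. If packet $n+1$ is off, then $D\lesssim t_n^{68}$. If it is on, then $D\gtrsim t_n^{-7}$ provided
\begin{equation}\label{rect}
|x'-y_{n+1}(t)|\le\tau_{n+1}/2,\qquad|(x'-y_{n+1}(t))\cdot e_n|\le\tau_{n+2}/8.
\end{equation}
\end{lemma}
\begin{proof}
Let $z=(t,x,v)\in P_{n+1}$, and follow a typical path back to time $s_n$. On this interval $|X^1_s-x_1|\lesssim\tau_nt_n^{-12}\nu_n$. So at $Z_s$, and at every point of $P_n$ above $(s,X_s)$,
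\begin{equation}\label{frozen}
\xi_n=\frac{x_1}{t_n\nu_n}+O(t_n^{87}),\qquad|\xi_n|\le6/t_n.
\end{equation}
Either $f(Z_{s_n})$ is negligible, or $Z_{s_n}\in P_{n+1}$ and \eqref{main} applies there with index $n+1$. In the second case, \eqref{frozen} shows that $Z_{s_n}\in\Sigma_{n+1}$ unless $E_{n+1}(Z_{s_n})=0$.

If packet $n+1$ is off, \eqref{fk} now gives $f(z)\lesssim t_n^{88}H_n$. Integrating in $v$ gives $D\lesssim t_n^{68}$. The other two bounds take three steps.

\emph{Step 1: the scattering rate is almost deterministic.} Consider the points $(s,X_s,v_*)$ of $P_n$. By \eqref{xi}, \eqref{frozen} and Lemma~\ref{l.conf}, at these points
\[
\pi_n=\zeta(t_n^{12}v_{*1}/\nu_n)+O(t_n)\qquad\text{if }|v_{*1}|\ge2t_n^{-11}\nu_n,
\]
because typical paths from them end outside the notch. The excluded values of $v_{*1}$ are a fraction $O(t_n)$ of its range. Integrating \eqref{main} in $v_*$, we obtain
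\[
\rho_n(s,X_s)=t_n^{-20}\nu_n^2\tau_n^{-1}\big[(C_\zeta+O(t_n))\tilde E(s)+O(t_n^{87})\big].
\]
Here $C_\zeta>0$ is a constant. The function $\tilde E(s)$ is the product of the first three factors of $E_n$ at time $s$, with $\xi_n$ replaced by $x_1/(t_n\nu_n)$ and $x'$ replaced by $x'-(t-s)i^{n+1}$. It depends neither on the path nor on $v$.

Put $\M_s=\xi_{n+1}(Z_s)$. By \eqref{rate} and Lemma~\ref{l.conf}(b) with index $n+1$, its quadratic variation typically grows at rate
\[
(1+\theta_s)\,r(s)+O(t_n^{67}/\tau_n),\qquad|\theta_s|\le\theta:=Ct_n.
\]
The function $r\ge0$ is deterministic and independent of $v$, and $B_0:=\int_{s_n}^tr\lesssim t_n^{-20}$.

\emph{Step 2: Gaussian barriers.} For $B\ge0$ and $m\in\R$ let
\[
\sigma_\pm=1+2(1\pm\theta)B,\qquad\Gamma_\pm(B,m)=\sigma_\pm^{-\frac{1\mp\theta}{2(1\pm\theta)}}\,e^{-m^2/\sigma_\pm}.
\]
Then $\Gamma_\pm(0,m)=e^{-m^2}$ and $|\partial_m^2\Gamma_\pm|\le2$. Moreover
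\[
\partial_B\Gamma_\pm-\frac{1+\theta_s}2\,\partial_m^2\Gamma_\pm=\Big[(\pm\theta-\theta_s)\frac{2m^2}{\sigma_\pm^2}+\frac{\pm\theta+\theta_s}{\sigma_\pm}\Big]\Gamma_\pm,
\]
which has the sign $\pm$. Apply It\^o's formula to $\Gamma_\pm(\int_{s_n}^sr,\M_s)$, stopping if the bound on the rate fails. With $m=\xi_{n+1}(z)$ this gives
\begin{equation}\label{gauss}
\Gamma_-(B_0,m)-O(t_n^{67})\le\E\,e^{-\M_{s_n}^2}\le\Gamma_+(B_0,m)+O(t_n^{67}).
\end{equation}
Since $\theta=O(t_n)$ and $B_0\lesssim t_n^{-20}$, we have
\[
\int_\R\Gamma_+(B_0,m)\,dm\lesssim1,\qquad\int_{|m|\le t_n^{-11}}\Gamma_-(B_0,m)\,dm\gtrsim1.
\]

\emph{Step 3: integration in $v$.} At fixed $(t,x)$ we have $dv_1\approx\nu_n\,dm$. On $P_{n+1}$ the range of $m$ has length $O(t_n^{-12})$.

By \eqref{main}, typically $f(Z_{s_n})\le H_{n+1}\big(e^{-\M_{s_n}^2}+O(t_n^{88})\big)$. So \eqref{fk} and \eqref{gauss} give $\rho_{n+1}\lesssim H_n\delta_n^2\nu_n$, that is, $D\lesssim t_n^{-8}$.

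Now let packet $n+1$ be on, and assume \eqref{rect}. Restrict to $|v'-i^{n+1}|\le\delta_{n+1}/2$ and $|m|\le t_n^{-11}$. Then $|v_1|\lesssim t_n^{-11}\nu_n$, so $z\in P_{n+1}$. By Lemma~\ref{l.conf}(a), $Z_{s_n}$ typically lies in $P_{n+1}$ and in the band \eqref{band} of index $n+1$. The last two factors of $E_{n+1}$ equal $1$ there. Removing the factor $\zeta(t_{n+1}\xi_{n+1})$ causes a negligible error. Therefore
\[
f(Z_{s_n})\ge H_{n+1}\big(t_{n+1}e^{-\M_{s_n}^2}-O(t_n^{88})\big).
\]
Using \eqref{fk} and \eqref{gauss} again, we find $\rho_{n+1}\gtrsim t_nH_n\delta_n^2\nu_n$, that is, $D\gtrsim t_n^{-7}$.
\end{proof}

\begin{proposition}\label{p.chain}
For the unseeded datum all packets are off. For the seeded datum all packets are on.
\end{proposition}
\begin{proof}
We use downward induction on $n$. Consider a typical path from $z\in\Sigma_n$.

By Lemma~\ref{l.conf}(c), $|\xi_n|\le3/t_n$ along it. Hence $|X^1_s|\le5\nu_n$ for $s\in I_n$, and Lemma~\ref{l.emit} applies at $(s,X_s)$ when $n<N$. By \eqref{xi}, $|v_1|\lesssim t_n^{-2}\nu_n$, so $\zeta(t_n^{12}V_0^1/\nu_n)=1$. In particular, the seeded packet $N$ is on.

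In the remaining cases let $\M_s=\xi_{n-1}(Z_s)$. It starts in $[-t_n^{-2}/2,t_n^{-2}/2]$. By \eqref{rate} and Lemma~\ref{l.conf}(b), its total quadratic variation $\mathcal V$ is comparable to
\[
\nu_n^{-2}\int_{I_n}\rho_{n+1}(s,X_s)\,ds,
\]
up to an additive error $O(t_n^{200})$.

\emph{Unseeded datum.} If $n=N$, or if packet $n+1$ is off, then typically $\mathcal V\le1$. So typically $|\M_0|\le t_n^{-2}$, and $\pi_n(z)$ is negligible. Thus packet $n$ is off.

\emph{Seeded datum.} Let packet $n+1$ be on, and let $z$ satisfy \eqref{band}. By \eqref{geom} and Lemma~\ref{l.conf}(a),
\[
X'_s-y_{n+1}(s)=x'-y_n(s_{n-1})+\sqrt2\,(s-t_n)e_n+O(t_n^{100}\tau_n).
\]
Also $|x'-y_n(s_{n-1})|\le2\tau_n$. So $(s,X_s)$ satisfies \eqref{rect} on a subinterval of $I_n$ of length $\gtrsim\tau_n$. By Lemma~\ref{l.emit}, typically
\[
\mathcal V_-:=C^{-1}t_n^{-7}\le\mathcal V\le Ct_n^{-8}=:\mathcal V_+.
\]
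Write the increment of $\M$ as a Brownian motion evaluated at its quadratic variation. With probability $\gtrsim1$, this Brownian motion exceeds $2\sqrt{\mathcal V_-}$ at time $\mathcal V_-$. Given that, it stays above $\sqrt{\mathcal V_-}$ until time $\mathcal V_+$ with probability $\gtrsim(\mathcal V_-/\mathcal V_+)^{1/2}$, by the reflection principle.

Since $\sqrt{\mathcal V_-}\ge3t_n^{-2}$, a typical path in this event ends with $\M_0\ge2t_n^{-2}$, which is outside the notch. Hence $\pi_n(z)\gtrsim t_n^{1/2}$. For $n_0$ large this gives $\pi_n(z)\ge t_n$, so packet $n$ is on.

The definitions of on and off contain no implicit constants. So no constants accumulate in the induction, and one choice of $n_0$ serves for all $N$.
\end{proof}

\section{Putting everything together}\label{s.put}

\begin{proof}[Proof of Theorem~\ref{t.ex}]
Apply Proposition~\ref{p.lim} to the fixed datum $\fin$, and use \eqref{apriori}. It remains to treat continuous $\fin$. If $\fin=0$, then $f=0$. Otherwise $\fin$ has a positive lower bound on a ball, so $f$ is continuous for $t>0$.

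Apply \eqref{fk} and \eqref{bern} to \eqref{app}, stopping paths when $|V_s-v|=1$. This shows that $f^\eps(t,x,v)\to\fin(x,v)$ locally uniformly as $(t,\eps)\to(0,0)$. So $f$ is continuous at $t=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.un}]
In both cases $f$ is classical. By Lemma~\ref{l.comp}, $f$ and $g$ are $O(\vv^{-15})$. The difference $w=g-f$ satisfies $w(0)=0$ and
\[
Yw=Q(g,w)+Q(w,f).
\]
We use the weights $W=W_{14,x_0}$. Covering $\R^3$ by unit balls shows that, for any $\phi(x)\ge0$,
\begin{equation}\label{ul}
\int W\phi\,dx\lesssim\vv^{17}\sup_{\tilde x}\int_{B_1(\tilde x)}\phi\,dx.
\end{equation}

\emph{Part (a).} Write $Q(w,f)=\nabla_v\cdot J$ with $J=\bar a[w]\nabla_vf-\bar b[w]f$. Put
\[
\mu(t,x)=\|\vv^5w\|_{H_v^{-1}}.
\]
As functions of $v_*$, both $\jap{v_*}^{-5}a(v-v_*)$ and $\jap{v_*}^{-5}b(v-v_*)$ have $H^1$ norm $O(\vv^3)$. Hence
\[
|J|\lesssim\mu\vv^3(|\nabla_vf|+f).
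\]
By \eqref{nv} and Lemmas~\ref{l.pos} and~\ref{l.coef}, Lemma~\ref{l.reg} applies at every $(t_0,x_0)$ with the same $c_1$. Letting $\eps\to0$, we get on $(0,T]\times\R^6$
\begin{equation}\label{J}
\bar a[f]\gtrsim G,\qquad|\nabla_vf|\lesssim t^{-1/2}\vv^{3/2-15},\qquad|J|^2\lesssim t^{-1}\mu^2\vv^{-21}.
\end{equation}
By Lemma~\ref{l.comp}, choose $\tau\le1$ so that $\bar a[g]\gtrsim G$ on $[0,\tau]$. Define
\[
\Phi=\sup_{x_0}\int_0^\tau\!\!\int W|J|^2.
\]
This is finite. Indeed $\mu$ is bounded, and Lemma~\ref{l.en}, applied to $f$ itself with $m=20$, bounds $\int_0^\tau\!\int W\vv^6|\nabla_vf|^2$.

Lemma~\ref{l.en}, applied to $w$ and $-w$, gives
\begin{equation}\label{enw}
\sup_{t\le\tau}\int Ww^2+\int_0^\tau\!\!\int W\bar a[g]\nabla_vw\cdot\nabla_vw\lesssim\Phi.
\end{equation}
We have $Yw=\nabla_v\cdot K$ with $K=\bar a[g]\nabla_vw-\bar b[g]w+J$, and
\[
|K|^2\lesssim\vv^3\,\bar a[g]\nabla_vw\cdot\nabla_vw+\vv^4w^2+|J|^2.
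\]
Let $u=\zeta(|x-x_0|)\vv^5w$. On its support $W\approx\vv^{14}$. So \eqref{enw} yields
\[
\int_0^\tau\big(\|u\|^2_{L^2_xH_v^1}+\|Yu\|^2_{L^2_xH_v^{-1}}\big)\,dt\lesssim\Phi.
\]
Now use \eqref{J} and \eqref{ul}, noting that $\vv^{17-21}$ is integrable, and then Lemma~\ref{l.hardy}. We obtain
\[
\Phi\lesssim\sup_{x_0}\int_0^\tau\!\!\int_{B_1(x_0)}\mu^2\,dx\,\frac{dt}t\lesssim\tau^{1/3}\Phi.
\]
For small $\tau$ this forces $\Phi=0$, and then $w=0$ on $[0,\tau]$ by \eqref{enw}.

By Lemma~\ref{l.pos}, $f(t)$ satisfies \eqref{nv} with constants uniform in $t\le T$. So the argument can be repeated on consecutive intervals of a fixed length, up to time $\min(T,T')$.

\emph{Part (b).} By Lemma~\ref{l.w2}, for $t\le T_1$,
\[
|Q(w,f)|\lesssim\|\vv^5w\|_{L^2_v}\,\vv^3e^{-d_0\Lambda/2}.
\]
Let $\mathcal E(t)=\sup_{x_0}\int Ww(t)^2$, which is bounded. Apply Lemma~\ref{l.en} to $\pm w$, with $S=\pm Q(w,f)$ and $J=0$. By \eqref{ul} we get $\mathcal E(t)\lesssim\int_0^t\mathcal E$. Hence $w=0$.
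\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.non}]
The functions $F_n$ and $F_n^*$ are bounded by $H_n$, and their gradients are $O(H_nt_n^{-p-1})$. So their $C^\alpha$ norms are
\[
O\big(t_n^{\,p-508-\alpha(p+1)}\big).
\]
Choose $p\ge1200$ so that this exponent is positive, and then take $n_0$ large. The datum
\[
\fin=\sum_{n\ge n_0}F_n
\]
is nonnegative, compactly supported, and as small as we like in $C^\alpha$. Both the seeded and the unseeded data converge to it in $C^\alpha$ as $N\to\infty$, and all of them dominate $F_{n_0}$.

Let $z_n$ be the point with $t=s_{n-1}$, $x=(0,y_n(s_{n-1}))$ and $v=(0,i^n)$. It lies in $\Sigma_n$ and in the band \eqref{band}, and $E_n(z_n)=1$. By \eqref{main} and Proposition~\ref{p.chain}, for $n_0\le n\le N$,
\begin{equation}\label{gap}
f(z_n)\le\tfrac14t_nH_n\ \text{ (unseeded)},\qquad f(z_n)\ge\tfrac12t_nH_n\ \text{ (seeded)}.
\end{equation}
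Each of these solutions is a locally uniform limit of solutions of \eqref{app} for $t>0$. For each $N$ and each of the two data, choose such an approximation with $\eps\le1/N$ and with error at most $1/N$ at $z_{n_0},\dots,z_N$.

Apply Proposition~\ref{p.lim} to the two resulting sequences. We obtain two classical solutions on $[0,1]$ with datum $\fin$, both positive for $t>0$. They are continuous at $t=0$ by the argument in the proof of Theorem~\ref{t.ex}. They decay faster than any power of $\vv$ by Lemma~\ref{l.comp}.

The first solution satisfies the first bound in \eqref{gap}, and the second satisfies the second, for every $n\ge n_0$. So they differ at each $z_n$, and the times $s_{n-1}$ tend to $0$.
\end{proof}

\end{document}
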